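\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true, citecolor=black]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\e}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\cd}{\operatorname{\delta}}

\newtheorem{theo}{{\sc Theorem}}
\newtheorem{cor}{{\sc Corollary}}[section]
\newtheorem{lem}[cor]{{\sc Lemma}}
\newtheorem{prop}[cor]{{\sc Proposition}}
\theoremstyle{remark}
\newtheorem{rem}[cor]{Remark}
\numberwithin{equation}{section}

\title[Stable closed geodesics and $L^\infty$ growth]{Stable closed geodesics force polynomial\\ $L^\infty$ growth of eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a compact Riemannian manifold of dimension $n\geq 2$ has an elliptic closed geodesic with Diophantine Floquet exponents. We prove that every orthonormal eigenbasis contains at least $\lambda^{n-\e}$ eigenfunctions of frequency at most $\lambda$ whose $L^\infty$ norm is at least $\lambda^{1/6-\e}$. No integrability, twist or genericity is assumed. The reason is that almost all quasimodes in a large family attached to the geodesic are sums of at most $\lambda^\e$ true eigenfunctions. We obtain this by counting lattice points on level sets of the quantum Birkhoff normal form.
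\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $n\geq 2$. Throughout, $\{u_j\}$ is an arbitrary orthonormal basis of $L^2(M)$ with
$$
-\Delta_g u_j=\lambda_j^2u_j,\qquad \lambda_j\geq 0.
$$
H\"ormander's bound \cite{Ho68} is $\|u_j\|_{L^\infty}\leq C(1+\lambda_j)^{\frac{n-1}{2}}$. Much is known about what large eigenfunctions imply for the geodesic flow \cite{SZ02,STZ11} and for their defect measures \cite{Gal}. Much less is known in the opposite direction: which features of the flow force eigenfunctions to be large? The constructions that show the above results to be sharp, such as \cite[Theorem 3]{Gal}, produce quasimodes. Power growth of true eigenfunctions has mostly been obtained from symmetry, complete integrability \cite{TZ02,TZ03} or arithmetic \cite{RS94}.

The classical test case is a stable closed geodesic. It carries quasimodes of infinite order whose $L^\infty$ norms grow polynomially \cite{BL68,Ra76,CdV77}. However, as Arnold stressed \cite{Ar72}, quasimodes need not resemble modes. A quasimode is a combination of the eigenfunctions with eigenvalue in a very short interval, and Weyl's law allows that interval to contain about $\lambda^{n-1}$ eigenvalues. This is more than enough to hide all of the growth.

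In this article we show that this cannot happen to most of the quasimodes, under a condition on the linearized flow alone. We call a primitive closed geodesic $\gamma$ \emph{Diophantine elliptic} if its linearized Poincar\'e map has eigenvalues $e^{\pm2\pi i\alpha_1},\dots,e^{\pm 2\pi i\alpha_{n-1}}$ with $\alpha\in\R^{n-1}$, and there are $c,\tau>0$ such that
\begin{equation}
\label{e:dioph}
|j+\alpha\cdot q|\geq c|q|^{-\tau},\qquad j\in\Z,\quad 0\neq q\in \Z^{n-1}.
\end{equation}
Almost every $\alpha$ satisfies~\eqref{e:dioph}, and the condition does not depend on how the $\alpha_i$ are chosen.

\begin{theo}
\label{t:growth}
Suppose that $(M,g)$ has a Diophantine elliptic closed geodesic. Then for every $\e>0$ there is $\lambda_0$ such that, for every orthonormal eigenbasis and all $\lambda\geq\lambda_0$,
$$
\#\big\{j\,:\,\lambda_j\leq \lambda,\ \|u_j\|_{L^\infty}\geq \lambda^{\frac16-\e}\big\}\geq \lambda^{n-\e}.
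$$
\end{theo}

The hypothesis involves only the curvature of $g$ along one curve. It places no condition on the nonlinear Birkhoff invariants of $\gamma$, or on the metric elsewhere.

Theorem~\ref{t:growth} follows from a statement about modes and quasimodes. Rescale $g$ so that $\gamma$ has length $2\pi$. Fix $0<\e<\frac15$ and, for a large integer $\lambda$, put
\begin{equation}
\label{e:box}
\kappa:=\lambda^{1-\e},\qquad B_\lambda:=\big\{k=(m,q)\in\Z\times\Z^{n-1}\,:\,\lambda\leq m\leq\lambda+\kappa,\ \kappa\leq q_i\leq 2\kappa\big\}.
\end{equation}
For $k\in B_\lambda$, let $\psi_k$ be the $L^2$ normalized quasimode of $\gamma$ with longitudinal quantum number $m$ and transverse quantum numbers $q$. Its definition is recalled in Section~\ref{s:quasi}. It concentrates on an almost invariant torus at distance about $\lambda^{-\e/2}$ from $\gamma$.

\begin{theo}
\label{t:modes}
Let $\gamma$ be Diophantine elliptic and $0<\e<\frac15$. There is $C>0$ with the following property. For all large $\lambda$ there are a set $G_\lambda\subset B_\lambda$ with $|B_\lambda\setminus G_\lambda|\leq C\lambda^{-\e}|B_\lambda|$ and intervals $I_k\subset[\lambda-C\kappa,\lambda+C\kappa]$, $k\in G_\lambda$, such that
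\begin{enumerate}
\item each $I_k$ contains at most $\lambda^{(n+1)\e}$ of the $\lambda_j$, counted with multiplicity;
\item no real number lies in more than $\lambda^\e$ of the $I_k$;
\item uniformly in $k\in G_\lambda$,
$$
\psi_k=\sum_{\lambda_j\in I_k}\langle\psi_k,u_j\rangle u_j+O_{L^\infty}(\lambda^{-\infty}).
$$
\end{enumerate}
\end{theo}

In particular, for each $k\in G_\lambda$ some true eigenfunction satisfies $|\langle u_j,\psi_k\rangle|^2\geq\frac12\lambda^{-(n+1)\e}$. There is also a purely spectral consequence. Weyl's law by itself only guarantees $c\lambda$ distinct frequencies below $\lambda$, and the round sphere has no more.

\begin{cor}
\label{c:distinct}
If $(M,g)$ has a Diophantine elliptic closed geodesic then, for every $\e>0$ and all large $\lambda$, the $\lambda_j\leq\lambda$ take at least $\lambda^{n-\e}$ distinct values.
\end{cor}

\begin{rem}
\begin{enumerate}
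\item Some non-resonance condition is needed in Theorem~\ref{t:growth}. On the round sphere every Poincar\'e map is the identity, and there are eigenbases with $\|u_j\|_{L^\infty}=O(\sqrt{\log\lambda_j})$ \cite{BuLe13}.
\item It matters that the invariant object is a closed geodesic. The square flat torus has Diophantine Lagrangian tori and nondegenerate twist, yet only $O(\lambda^2)$ distinct frequencies below $\lambda$. So for $n\geq3$ the conclusion of Corollary~\ref{c:distinct} does not follow from the existence of KAM tori.
\item The exponent $\frac16$ is that of a fold caustic. We do not obtain the exponent $\frac{n-1}{4}$ of the fundamental Gaussian beam, and we do not claim that $\frac16$ is optimal. Also, the mass that Theorem~\ref{t:modes} places on a single torus is an arbitrarily small negative power of $\lambda$ rather than a constant, so it need not be visible in a defect measure.
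\end{enumerate}
\end{rem}

\subsection{Relation with previous results}

Toth and Zelditch \cite{TZ02,TZ03} proved polynomial lower bounds for joint eigenfunctions of quantum completely integrable Laplacians. They also raised the question of how much of this survives for non-integrable systems that only possess good quasimodes. Theorem~\ref{t:growth} shows that polynomial growth survives in every dimension and in every eigenbasis.

Quasimodes near elliptic closed geodesics and KAM tori were constructed by Babich--Lazutkin \cite{BL68}, Ralston \cite{Ra76}, Colin de Verdi\`ere \cite{CdV77} and Lazutkin \cite{La93}. We use them in the form given by the normal form theorem of Guillemin \cite{Gu96} and Zelditch \cite{Ze97}. It is well known that quasimodes give information on modes once spectral clustering is controlled; see for instance \cite{Ze04}. Hassell \cite{Ha10}, Gomes \cite{Go23} and Gomes--Hassell \cite{GH22} obtain such control by varying a parameter. The closest result to Theorem~\ref{t:modes} is \cite{GH22}: in dimension two, for almost every member of suitable one-parameter families of KAM systems, eigenfunctions have positive mass on individual tori. That conclusion is stronger than ours by a small power of $\lambda$. On the other hand, Theorem~\ref{t:modes} applies to each individual metric, holds in all dimensions, and needs no twist condition.

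\subsection{Comments on the proof}

The quasi-eigenvalue of $\psi_k$ is given by a formal series $K(k)=m+\alpha\cdot q+\cdots$. Suppose that the $\kappa^n$ numbers $K(k)$, $k\in B_\lambda$, were essentially distinct. Only $O(\kappa\lambda^{n-1})$ eigenvalues lie in the relevant range, so a typical quasimode would then involve $O((\lambda/\kappa)^{n-1})$ of them. The difficulty is therefore to show that $K$ rarely takes the same value many times on the lattice. We must do this with no information on the nonlinear terms of $K$, which may vanish, be algebraic, or form a divergent series.

We argue that many coincidences $K(k)\approx K(k')$ force a first integral. The determinant method of Bombieri--Pila \cite{BP89}, used as in Pila--Wilkie \cite{PW06}, places many of the pairs $(k,k')$ on an algebraic variety over $\mathbb Q$ on which $K(k)=K(k')$ identically. A quantitative form of Hilbert's irreducibility theorem turns this variety into a polynomial vector field with integer coefficients that annihilates $K$. The closed geodesic corresponds to the \emph{rational} ray $q=0$. Along this ray $\nabla K\to(1,\alpha)$, so the leading coefficient of the vector field is an integer relation for $(1,\alpha)$. This contradicts~\eqref{e:dioph}.

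The relations above hold only modulo $O(\lambda^{-\infty})$, and their coefficients grow with $\lambda$. We make them exact by working in Robinson's field of asymptotic numbers \cite{LR75}, where $K$ converges. The determinant estimate is of the kind used in \cite{BN17,CCL15}, and the logarithmic measure of size for finite sets is taken from \cite{Hr13}.

\section{Consequences of Theorem~\ref{t:modes}}

In Section~\ref{s:quasi} we prove the following bound.

\begin{lem}
\label{l:caustic}
There is $c>0$ such that $\|\psi_k\|_{L^\infty}\geq c\kappa^{1/6}$ for all large $\lambda$ and all $k\in B_\lambda$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{t:growth} and Corollary~\ref{c:distinct}]
Let $k\in G_\lambda$. By parts (1) and (3) of Theorem~\ref{t:modes}, Lemma~\ref{l:caustic} and Cauchy--Schwarz,
$$
c\kappa^{1/6}\leq \lambda^{(n+1)\e/2}\max_{\lambda_j\in I_k}\|u_j\|_{L^\infty}+O(\lambda^{-\infty}).
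$$
Hence $I_k$ contains some $\lambda_{j(k)}\leq 2\lambda$ with $\|u_{j(k)}\|_{L^\infty}\geq c\lambda^{\frac16-(n+1)\e}$. By part (2), the numbers $\lambda_{j(k)}$ take at least $\lambda^{-\e}|G_\lambda|\geq c\lambda^{n-(n+1)\e}$ distinct values. None of the constants depends on the basis. Since $\e$ is arbitrary, both statements follow on replacing $\lambda$ by $\lfloor\lambda/2\rfloor$.
\end{proof}

\section{Quasimodes and their $L^\infty$ norms}
\label{s:quasi}

\subsection{The normal form}

Let $d=n-1$. On $(\R/2\pi\Z)_s\times\R^d_y$, with dual variables $(\sigma,\eta)$, let $\mc C=\{y=\eta=0,\ \sigma>0\}$. Near $\mc C$ the operators
$$
A_i=\tfrac12\big(D_s^{-1}D_{y_i}^2+D_sy_i^2-1\big),\qquad 1\leq i\leq d,
$$
are pseudodifferential. If $H_q$ denotes the normalized Hermite function, then
$$
\varphi_k(s,y)=(2\pi)^{-1/2}e^{ims}\prod_{i=1}^d m^{1/4}H_{q_i}(m^{1/2}y_i)
$$
satisfies $D_s\varphi_k=m\varphi_k$ and $A_i\varphi_k=q_i\varphi_k$. We use the following theorem of Guillemin \cite{Gu96} and Zelditch \cite[Theorem B]{Ze97}. It only requires $1,\alpha_1,\dots,\alpha_d$ to be linearly independent over $\mathbb Q$.

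\begin{prop}
\label{p:bnf}
There is a homogeneous canonical transformation $\chi$ from a conic neighborhood of $\mc C$ to a conic neighborhood of the lift of $\gamma$, an elliptic Fourier integral operator $W$ of order zero associated with $\chi$, and a formal series
\begin{equation}
\label{e:K}
K(m,q)=m+\alpha\cdot q+c_0+\sum_{j\geq1}p_j(q)m^{-j},\qquad \deg p_j\leq j+1,
\end{equation}
with real coefficients, such that the following holds. If $K_J$ is the truncation of~\eqref{e:K} to $j\leq J$, then microlocally near $\mc C$
$$
\sqrt{-\Delta_g}\,W=W\big(K_J(D_s,A)+R_J\big).
$$
Here $R_J$ is a sum over $0\leq j\leq J+1$ of operators of order $1-j$ whose symbols vanish to order $2(J+1-j)$ on $\mc C$.
\end{prop}

The signs and integer parts of the $\alpha_i$ are chosen suitably here. The series is often written in inverse powers of $m+\alpha\cdot q+\text{const}$, and a Maslov correction may shift $m$ by a constant. Re-expanding in $m^{-1}$ gives the form~\eqref{e:K} in either case.

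For $k\in B_\lambda$, the function $\varphi_k$ is microlocalized, up to $O(\lambda^{-\infty})$, to frequencies comparable to $\lambda$ in an $O(\lambda^{-\e/2})$ conic neighborhood of $\mc C$. Thus $\|W\varphi_k\|_{L^2}\asymp1$, and we define
$$
\psi_k:=W\varphi_k/\|W\varphi_k\|_{L^2}.
$$
Each factor of $y_i$ or $D_s^{-1}D_{y_i}$ applied to $\varphi_k$ contributes $O((\kappa/\lambda)^{1/2})$. Therefore, for every $J$,
\begin{equation}
\label{e:quasi}
\big\|\big(\sqrt{-\Delta_g}-K_J(k)\big)\psi_k\big\|_{L^2}\leq C_J\lambda^{1-\e J},\qquad \|\psi_k\|_{H^{2n}}\leq C\lambda^{2n}.
\end{equation}
The degree bound in~\eqref{e:K} gives
\begin{equation}
\label{e:trunc}
|K_{J'}(k)-K_J(k)|\leq C_{J'}\lambda^{1-\e J},\qquad k\in B_\lambda,\quad J\leq J'.
\end{equation}

\subsection{Proof of Lemma~\ref{l:caustic}}

We use the standard semiclassical calculus \cite{Zw12}. Put
$$
h=m^{-1},\qquad r=(\kappa h)^{1/2}\asymp\lambda^{-\e/2},\qquad \hbar=h/r^2=\kappa^{-1}.
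$$
With semiclassical parameter $h$, the function $\varphi_k$ is associated with the Lagrangian torus
$$
\Lambda_k=\{\sigma=1,\ y_i^2+\eta_i^2=h(2q_i+1)\},
$$
whose radii are comparable to $r$. Let $\Lambda=\chi(\Lambda_k)\subset T^*M$. The projection of $\Lambda$ to $M$ lies in a thin tube about $\gamma$. It cannot be a local diffeomorphism everywhere, since its image would then be open and closed in $M$. So there is a point $\rho\in\Lambda$ at which $T_\rho\Lambda$ contains a nonzero vertical vector.

\smallskip\noindent\emph{Rescaling.} Write $\rho=(x_0,\xi_0)$ in a chart from a fixed finite atlas, and let
$$
Z_\rho f(x)=r^{n/2}e^{-irx\cdot\xi_0/h}f(x_0+rx).
$$
This unitary map sends $h$-microlocalization at $\rho+r(x,\xi)$ to $\hbar$-microlocalization at $(x,\xi)$. Define $Z_{\rho'}$ in the same way at $\rho'=\chi^{-1}(\rho)$. Two facts hold near the origin, uniformly in $k$ and $\lambda$.

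First, $r^{-1/2}Z_{\rho'}\varphi_k$ is independent of $s$. Up to a constant, it is a product of translated and modulated functions $\kappa^{1/4}H_{q_i}(\kappa^{1/2}y_i)$ with $1\leq q_i/\kappa\leq2$. By the WKB asymptotics of Hermite functions, it is an $\hbar$-Lagrangian state with symbol bounded above and below. Its Lagrangian is the product of a line with circles of radii between $1$ and $3$.

Second, $Z_\rho WZ_{\rho'}^{-1}$ is an elliptic $\hbar$-Fourier integral operator, with canonical transformation $r^{-1}(\chi(\rho'+r\,\cdot)-\rho)$. Indeed, a phase function for $W$ is dilated by $r$ about the base point, stripped of its affine part and divided by $r^2$, while the amplitude is simply dilated. All of these data remain bounded in $C^\infty$ and nondegenerate as $r\to0$.

Consequently $f:=r^{-1/2}Z_\rho\psi_k$ is, microlocally near $(0,0)$, an $\hbar$-Lagrangian state with uniformly smooth data and symbol bounded below. Its Lagrangian has a vertical tangent vector at $(0,0)$. Since $r\leq1$, we have $\|\psi_k\|_{L^\infty}\geq\|f\|_{L^\infty}$. It remains to show that $\|f\|_{L^\infty}\geq c\hbar^{-1/6}$.

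\smallskip\noindent\emph{Testing at the caustic.} Multiplication by $e^{-it|x|^2/2\hbar}$ preserves $|f|$ and shears the Lagrangian, keeping vertical vectors vertical. Any Lagrangian plane becomes transverse to $\{\xi=0\}$ for some $t\in\{0,\dots,n\}$. By compactness of the Lagrangian Grassmannian, the transversality is uniform. We may therefore assume that the Lagrangian is $\{(\nabla S(\xi),\xi)\}$ near the origin. For a fixed cutoff $\chi_0$ equal to one near $x=0$, and for small $\xi$, the unitary semiclassical Fourier transform is then
$$
\mc F_\hbar(\chi_0f)(\xi)=b(\xi)e^{-iS(\xi)/\hbar}+O(\hbar^\infty).
$$
Here $b$ and $S$ are uniformly smooth, $|b(0)|\geq c$, $S(0)=0$ and $\nabla S(0)=0$. The vertical tangent vector lies in $\ker S''(0)$, and after a rotation we take it to be the first coordinate vector. Writing $\xi=(\xi_1,\xi')$, we get $|S(\xi)|\leq C(|\xi'|^2+|\xi|^3)$.

Let $0\leq\beta\in C_c^\infty(\R^n)$ be nonzero and supported in a sufficiently small ball about $0$, and put $\beta_\hbar(\xi)=\beta(\hbar^{-1/3}\xi_1,\hbar^{-1/2}\xi')$. On the support of $\beta_\hbar$ we have $|S|\leq\hbar/10$ and $b=b(0)+o(1)$. The convolution kernel of $\beta_\hbar(\hbar D)$ has $L^1$ norm independent of $\hbar$. Hence
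$$
C\|f\|_{L^\infty}\geq\big|\beta_\hbar(\hbar D)(\chi_0f)(0)\big|\geq c\,\hbar^{-\frac n2}\hbar^{\frac13+\frac{n-1}{2}}=c\,\hbar^{-1/6}.\qed
$$

\section{Algebraic and non-archimedean preliminaries}
\label{s:prelim}

\subsection{Asymptotic numbers and counting}

Fix a sequence of integers $\lambda_N\to\infty$, let $\kappa_N=\lambda_N^{1-\e}$, and fix a non-principal ultrafilter $\mc U$ on $\mathbb N$. In this section and the next, $\lambda_N$ refers to this sequence and not to an eigenvalue. ``Most $N$'' means all $N$ in a set belonging to $\mc U$.

A real sequence $x=(x_N)$ is \emph{moderate} if $|x_N|\leq\lambda_N^C$ for some $C$ and most $N$. For such a sequence put
$$
|x|_*=\exp\Big(\lim_{\mc U}\frac{\log|x_N|}{\log\kappa_N}\Big).
$$
The moderate sequences, modulo those with $|x|_*=0$, form a field with ultrametric absolute value $|\cdot|_*$. Let $\K$ be its completion. It contains $\R$, whose nonzero elements have absolute value one. It also contains elements $\lambda,\kappa$ with $|\lambda|_*>|\kappa|_*>1$.

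Let $\bZ$ be the ring of moderate integer sequences, modulo equality for most $N$. Then
\begin{equation}
\label{e:liouville}
|x|_*\geq1\quad\text{for }0\neq x\in\bZ.
\end{equation}
So $\bZ$ and its field of fractions $F$ embed in $\K$. An identity between elements of $F$ is an exact identity between rational numbers for most $N$. By~\eqref{e:dioph}, $|j+\alpha\cdot q|_*>0$ for every nonzero $(j,q)\in\bZ^n$. In other words,
\begin{equation}
\label{e:indep}
1,\alpha_1,\dots,\alpha_{n-1}\text{ are linearly independent over }F\text{ in }\K.
\end{equation}
This is the only use of the Diophantine condition.

Let $B$ denote the sequence of boxes $B_{\lambda_N}$. A \emph{subset} $X$ of $B$ or of $B\times B$ means a sequence of subsets $X_N$. Its points are the sequences $a_N\in X_N$, regarded as vectors with entries in $\bZ$. Its \emph{exponent} is
$$
\cd(X)=\lim_{\mc U}\frac{\log|X_N|}{\log\kappa_N}.
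$$
The exponent of a finite union is the largest of the exponents. A polynomial over $F$ is represented by a sequence of rational polynomials of bounded degree, so intersecting a subset with a variety over $F$ gives another subset. The zeros in $B$ of a nonzero polynomial over $F$ have exponent at most $n-1$.

\subsection{A form of Hilbert's irreducibility theorem}

We use the following case of Heath-Brown's bound \cite[Theorem 15]{HB02}. Let $G\in\Z[s,w]$ be absolutely irreducible of degree at most $D$, and monic of degree at least two in $w$. Then for all $\theta>0$ and $B_1,B_2\geq2$,
\begin{equation}
\label{e:HB}
\#\{(s,w)\in\Z^2:|s|\leq B_1,\ |w|\leq B_2,\ G(s,w)=0\}\leq C_{D,\theta}(B_1B_2)^\theta B_1^{1/2}.
\end{equation}
The constant does not depend on the coefficients of $G$.

\begin{lem}
\label{l:hilbert}
Let $R\in\bZ[k_1,\dots,k_n,w]$ be absolutely irreducible over $F$ and monic of degree at least two in $w$. Then the set $X$ of $k\in B$ for which $R(k,\cdot)$ has a root in $F$ satisfies $\cd(X)\leq n-\frac12$.
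\end{lem}

\begin{proof}
Represent $R$ by integer polynomials $R_N$ that are monic in $w$. Rational roots of $R_N(k,\cdot)$ are integers, and they are bounded by $\lambda_N^C$ for $k\in B_{\lambda_N}$.

By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo83}, the preimage of a general line under the finite map $\{R=0\}\to\mathbb A^n$ is geometrically integral. So there is a nonzero polynomial $E(a,b)$ over $F$ such that $R(a+sb,w)$ is absolutely irreducible in $(s,w)$ whenever $E(a,b)\neq0$. Fix $b\in\Z^n$ with $E(\cdot,b)\not\equiv0$. In bounded degree, absolute irreducibility is expressed by the non-vanishing of one of finitely many integer polynomials in the coefficients. Hence, for most $N$, the same implication holds for $R_N$ and $E_N$ at all integer points $a$ within distance $|b|\kappa_N$ of $B_{\lambda_N}$.

Now count pairs $(a,s)\in\Z^n\times\Z$ with $0\leq s\leq\kappa_N$ and $a+sb\in X_N$. There are at least $\kappa_N|X_N|$ of them. The point $a$ ranges over a box with $O(\kappa_N^n)$ elements, of which $O(\kappa_N^{n-1})$ satisfy $E_N(a,b)=0$. For each of the other points, \eqref{e:HB} leaves $O(\kappa_N^{1/2+\theta})$ values of $s$, for any $\theta>0$. Thus $\kappa_N|X_N|=O(\kappa_N^{n+1/2+\theta})$.
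\end{proof}

\subsection{Interpolation determinants}

Let $T=\K\langle x_1,\dots,x_l\rangle$ be the Tate algebra of power series converging on the closed unit polydisc, with its Gauss norm $\|\cdot\|$. We use the following standard facts \cite[Chapters 5--7]{BGR84}. The ring $T$ is Noetherian. Its completion at a $\K$-point $a$ is $\K[[x-a]]$, and Taylor expansion at $a$ is injective. If $\mathfrak p$ is prime, then all local rings of $T/\mathfrak p$ at maximal ideals have dimension $\dim T/\mathfrak p$. Finally, Noether normalization holds: if $\dim T/\mathfrak b=s$, there are $y_1,\dots,y_s\in T$ of norm at most one such that $T/\mathfrak b$ is a finite module over $\K\langle y_1,\dots,y_s\rangle$.

\begin{lem}
\label{l:det}
Let $\mathfrak b\subset T$ be a proper ideal with $\dim T/\mathfrak b\leq s$, where $s\geq1$, and let $0<\varrho<1$. There are $c,C>0$ such that
$$
\big|\det\big(g_i(a_j)\big)_{i,j=1}^\mu\big|_*\leq\big(C\max_i\|g_i\|\big)^\mu\varrho^{\,c\mu^{1+1/s}}
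$$
for all $\mu\geq1$, all $g_1,\dots,g_\mu\in T$, and all zeros $a_1,\dots,a_\mu\in\K^l$ of $\mathfrak b$ with $|a_j|_*\leq\varrho$.
\end{lem}

\begin{proof}
Take a Noether normalization $y$, with at most $s$ variables. Subtracting constants, we may assume that $y(0)=0$, so that $|y(a_j)|_*\leq\varrho$. Let $e_1,\dots,e_L\in T$ have norm at most one and generate $T/\mathfrak b$ over $\K\langle y\rangle$. By the open mapping theorem,
$$
g_i\equiv\sum_{\nu,\beta}c_{i,\nu,\beta}\,e_\nu y^\beta\pmod{\mathfrak b},\qquad|c_{i,\nu,\beta}|_*\leq C\|g_i\|.
$$
Expand the determinant by the Cauchy--Binet formula. Each term involves $\mu$ distinct pairs $(\nu,\beta)$, and is bounded by $(C\max\|g_i\|)^\mu\varrho^{\sum|\beta|}$. Only $O((1+u)^s)$ pairs have $|\beta|\leq u$, so $\sum|\beta|\geq c\mu^{1+1/s}-\mu$. The lemma follows from the ultrametric inequality.
\end{proof}

\section{Coincidences among quasi-eigenvalues}

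For $N\geq1$ let $J(N)=\lceil(N+2)/\e\rceil$.

\begin{prop}
\label{p:count}
Let $K$ be any real formal series of the form~\eqref{e:K} with $\alpha$ satisfying~\eqref{e:dioph}, and let $0<\e<\frac15$. There is $N$ such that, for all large $\lambda$, all but at most $\kappa^{n-1/4}$ points $k\in B_\lambda$ satisfy
\begin{equation}
\label{e:few}
\#\big\{k'\in B_\lambda\,:\,|K_{J(N)}(k)-K_{J(N)}(k')|\leq\lambda^{-N}\big\}\leq\kappa^\e.
\end{equation}
\end{prop}

\begin{proof}
Suppose not. Then for each $N$ there are arbitrarily large $\lambda_N$ for which the set $X_N$ of points violating~\eqref{e:few} has more than $\kappa_N^{n-1/4}$ elements. We take $\lambda_N\geq N$ larger than the constant $C_{J(N)}$ in~\eqref{e:trunc}, and use the notation of Section~\ref{s:prelim} for this sequence. For each $k\in X_N$ select exactly $\lceil\kappa_N^\e\rceil$ of the points $k'$ counted in~\eqref{e:few}. Let $S\subset B\times B$ be the resulting set of pairs $(k,k')$. Then
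$$
\cd(X)\geq n-\tfrac14,\qquad\cd(S)=\cd(X)+\e.
$$

The points of $B$ lie in the polydisc
$$
\mathbb D=\{k\in\K^n:|k-(\lambda,0)|_*\leq|\kappa|_*\}.
$$
On $\mathbb D$ the function $m^{-1}$ is analytic with Gauss norm $|\lambda|_*^{-1}$. So $p_j(q)m^{-j}$ has norm at most $|\kappa|_*^{j+1}|\lambda|_*^{-j}$, which tends to zero. Thus $K$ converges in the Tate algebra of $\mathbb D$. If $(k,k')$ is a point of $S$, then~\eqref{e:trunc} and the choice of $\lambda_N$ give $|K_J(k)-K_J(k')|_*\leq|\lambda|_*^{2-\e J}$ for every $J$. Therefore the analytic function
$$
f(k,k'):=K(k)-K(k')
$$
vanishes at every point of $S$.

\smallskip\noindent\emph{Step 1: a minimal variety.} For $\eta>0$, let $t(\eta)$ be the least dimension of an irreducible variety $V\subset\mathbb A^{2n}$ over $F$ with $\cd(S\cap V)\geq\cd(S)-\eta$. This is a monotone function with values in $\{0,\dots,2n\}$. So there is $\eta\leq\e/3$ with $t(\eta)=t(3\eta)=:t$. Choose $V$ of dimension $t$ with $\cd(S\cap V)\geq\cd(S)-\eta$. By minimality,
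\begin{equation}
\label{e:minimal}
\cd(S\cap V')<\cd(S)-3\eta\quad\text{for every proper subvariety }V'\subset V.
\end{equation}
Let $\pi(k,k')=k$. The fibres of $\pi$ on $S$ have exponent $\e$. Hence every nonempty Zariski open set $U\subset V$ satisfies
\begin{equation}
\label{e:dense}
\cd(S\cap U)\geq\cd(X)+\e-\eta,\qquad\cd\big(\pi(S\cap U)\big)\geq\cd(X)-\eta>n-\tfrac12.
\end{equation}

\smallskip\noindent\emph{Step 2: the geometry of $V$.} We claim that $\pi:V\to\mathbb A^n$ is dominant, that $t>n$, and that $F(k)$ is algebraically closed in the function field $F(V)$.

By the second inequality in~\eqref{e:dense}, no nonzero polynomial in $k$ vanishes on $V$. This proves dominance. If $t=n$, then each $k_i'$ is algebraic over $F(k)$, so the fibres of $\pi$ on a suitable $U$ have bounded cardinality. This gives $\cd(S\cap U)\leq\cd(X)$, contrary to the first inequality in~\eqref{e:dense}.

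Next, \eqref{e:dense} shows that $V$ has a smooth $F$-point. Hence $F$ is algebraically closed in $F(V)$. Suppose that $w\in F(V)$ is algebraic of degree at least two over $F(k)$. After multiplying $w$ by an element of $\bZ[k]$, we may assume that its minimal polynomial $R(k,w)$ is monic with coefficients in $\bZ[k]$. Since $F$ is algebraically closed in $F(k,w)$, the polynomial $R$ is absolutely irreducible. Let $U$ be an open set on which $w$ is regular. At each point of $S\cap U$, the value of $w$ is a root of $R(k,\cdot)$ in $F$. Lemma~\ref{l:hilbert} now contradicts~\eqref{e:dense}, and the claim is proved.

\smallskip\noindent\emph{Step 3: $f$ vanishes on a piece of $V$.} Let $U\subset V$ be the nonempty open set on which $V$ is smooth and $\pi$ is a submersion. For an $F$-point $a$ of $U$, let $\widehat{\mc O}_a$ be the completed local ring of $V$ over $\K$ at $a$. It is a ring of formal power series in $t$ variables. We claim that $f=0$ in $\widehat{\mc O}_a$ for some point $a$ of $S\cap U$.

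Suppose not. Cover $B\times B$ by $O(\kappa^\eta)$ cubes of side $\kappa^{1-\eta/2n}$. One of them meets $S\cap U$ in a set $S_1$ with
$$
\cd(S_1)\geq\cd(S)-2\eta.
$$
Fix a point $z_0$ of $S_1$ and use the coordinates $x=((k,k')-z_0)/\kappa$. Then $\mathbb D\times\mathbb D$ is the unit polydisc, and the points of $S_1$ satisfy $|x|_*\leq\varrho:=|\kappa|_*^{-\eta/2n}<1$.

Let $T$ be the Tate algebra in these coordinates. Let $\mathfrak a\subset T$ be generated by $f$ and the equations of $V$. At each point $a$ of $S_1$, the function $f$ is a nonzero element of the maximal ideal of $\widehat{\mc O}_a$. So $T/\mathfrak a$ has local dimension $t-1$ at $a$. Let $\mathfrak b$ be the intersection of those minimal primes over $\mathfrak a$ that vanish at some point of $S_1$. Then $\dim T/\mathfrak b\leq t-1$, and every point of $S_1$ is a zero of $\mathfrak b$.

Choose $t$ of the coordinates $k_i,k_i'$ that are algebraically independent on $V$. Let $g_1,\dots,g_\mu$ be the monomials of degree at most $D$ in these coordinates, so that $\mu\asymp D^t$ and $\|g_i\|\leq|\lambda|_*^D$. For any points $a_1,\dots,a_\mu$ of $S_1$, Lemma~\ref{l:det} gives
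$$
\big|\det\big(g_i(a_j)\big)\big|_*^{1/\mu}\leq C|\lambda|_*^D\varrho^{\,cD^{t/(t-1)}}.
$$
The right side is less than one when $D$ is large. The determinant lies in $\bZ$, so it vanishes by~\eqref{e:liouville}. Thus the vectors $(g_i(a))_i$, with $a$ a point of $S_1$, span a proper subspace of $F^\mu$. That is, some nontrivial $F$-linear combination of the $g_i$ vanishes on $S_1$. It does not vanish identically on $V$, which contradicts~\eqref{e:minimal}.

\smallskip\noindent\emph{Step 4: a polynomial vector field.} Fix a point $a$ as in Step 3. Since $\pi$ is a submersion at $a$, we can complete $k_1,\dots,k_n$ to local coordinates $(k,z)$ on $V$ at $a$, with the $z_l$ chosen among the $k_i'$. The fraction field of $\widehat{\mc O}_a$ contains $F(V)$. Every derivation of $F(V)$ over $F$ is an $F(V)$-linear combination of the coordinate derivatives, and so extends to this larger field.

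Since $t>n$, there is a nonzero derivation $\partial$ of $F(V)$ over $F$ that kills $k_1',\dots,k_n'$. The elements $v_i=\partial k_i$ are then not all zero. Applying $\partial$ to the identity $K(k)=K(k')$ gives
\begin{equation}
\label{e:relation}
\sum_{i=1}^nv_i\,(\partial_iK)(k)=0.
\end{equation}
Among all nonzero $v\in F(V)^n$ satisfying~\eqref{e:relation}, take one with the fewest nonzero entries, and normalize one entry to be $1$. The derivative $\partial_{z_l}$ kills $(\partial_iK)(k)$. So $\partial_{z_l}v$ also satisfies~\eqref{e:relation}, and it has fewer nonzero entries. Hence $\partial_{z_l}v=0$ for all $l$. This means that the $v_i$ are algebraic over $F(k)$, and by Step 2 they belong to $F(k)$.

Clearing denominators, we obtain a nonzero $v\in F[k]^n$ for which the Taylor series of $v\cdot\nabla K$ at $\pi(a)$ vanishes. Therefore
\begin{equation}
\label{e:firstIntegral}
v(m,q)\cdot\nabla K(m,q)=0\quad\text{on }\mathbb D.
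\end{equation}

\smallskip\noindent\emph{Step 5: restriction to the closed geodesic.} The polydisc $\mathbb D$ is centered at $(\lambda,0)$, so we may expand~\eqref{e:firstIntegral} in powers of $q$. Let $q^\beta$ be a monomial of least degree that occurs in $v$, and let $0\neq v^\beta(m)\in F[m]^n$ be its coefficient. The coefficient of $q^\beta$ in~\eqref{e:firstIntegral} gives
$$
v^\beta(m)\cdot\nabla K(m,0)=0,\qquad|m-\lambda|_*\leq|\kappa|_*.
$$
By~\eqref{e:K}, $\nabla K(m,0)=(1,\alpha)+\sum_{j\geq1}r_jm^{-j}$ with $r_j\in\R^n$. Let $v^\beta$ have degree $D$ and leading coefficient $0\neq w\in F^n$. Then $m^{-D}v^\beta(m)\cdot\nabla K(m,0)$ is a power series in $m^{-1}$ with bounded coefficients. It converges on the closed disc $|m^{-1}|_*\leq|\lambda|_*^{-1}$ and has infinitely many zeros there. By Weierstrass preparation it vanishes identically. Its constant term is $w\cdot(1,\alpha)$, which contradicts~\eqref{e:indep}.
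\end{proof}

\section{Proof of Theorem~\ref{t:modes}}

Take $N$ from Proposition~\ref{p:count} and let $J=J(N)$. Let $G_\lambda'\subset B_\lambda$ be the set of $k$ satisfying~\eqref{e:few}. Since $|B_\lambda|\asymp\kappa^n$ and $\e<\frac15$,
$$
|B_\lambda\setminus G'_\lambda|\leq\kappa^{n-1/4}\leq C\lambda^{-\e}|B_\lambda|.
$$
For $k\in G_\lambda'$ put
$$
I_k=\big[K_J(k)-\tfrac12\lambda^{-N},\,K_J(k)+\tfrac12\lambda^{-N}\big]\subset[\lambda-C\kappa,\lambda+C\kappa].
$$
If $I_k$ meets $I_{k'}$, then $k'$ is counted in~\eqref{e:few}. So no real number lies in more than $\kappa^\e\leq\lambda^\e$ of these intervals. This proves part (2).

By the sharp Weyl law \cite{Ho68}, the interval $[\lambda-C\kappa,\lambda+C\kappa]$ contains $O(\kappa\lambda^{n-1})$ of the $\lambda_j$. Hence
$$
\sum_{k\in G_\lambda'}\#\{j:\lambda_j\in I_k\}\leq C\lambda^\e\kappa\lambda^{n-1}=C\lambda^{n\e}\kappa^n.
$$
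At most $C\lambda^{-\e}\kappa^n$ terms in this sum exceed $\lambda^{(n+1)\e}$. Remove the corresponding $k$ from $G_\lambda'$ and call the result $G_\lambda$. Then $G_\lambda$ has the required size and part (1) holds.

Finally, let $\Pi_k=1_{I_k}(\sqrt{-\Delta_g})$ and fix $J'\geq J$. We have $\e J\geq N+2$. So by~\eqref{e:trunc}, for large $\lambda$ the number $K_{J'}(k)$ lies at distance at least $\frac14\lambda^{-N}$ from the complement of $I_k$. The spectral theorem and~\eqref{e:quasi} give
$$
\|(1-\Pi_k)\psi_k\|_{L^2}\leq C_{J'}\lambda^{N+1-\e J'},\qquad\|(1-\Pi_k)\psi_k\|_{H^{2n}}\leq C\lambda^{2n}.
$$
Since $J'$ is arbitrary, interpolation shows that $(1-\Pi_k)\psi_k=O(\lambda^{-\infty})$ in $H^n(M)\subset L^\infty(M)$. This proves part (3).\qed

\end{document}
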